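\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\cl}{cl}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbf T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\s}{\langle s\rangle}

\newtheorem{lem}{Lemma}[section]
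\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[lem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Non-stable $K_1$-functors over Laurent polynomials]
{Non-stable $K_1$-functors over Laurent polynomials: arbitrary characteristic and isotropic rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be any field, and let $G$ be a reductive group over $R=k[x_1^{\pm1},\dots,x_n^{\pm1}]$ with a
strictly proper parabolic subgroup and a tame maximal torus. For $n\neq2$ we show that the map
$K_1^G(R)\to K_1^G\bigl(k((x_1))\dots((x_n))\bigr)$ is injective if and only if $n=1$ or $G$ has isotropic
rank $\ge2$. For $n=2$ we settle the case $G=\SL_2$. We construct a surjection
$\SL_2(R)\to k/\ZZ$ that kills $E_2(R)$, and prove that its kernel is $E_2(R)$ when $k$ is algebraic over a
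finite field. Consequently, $\SL_2(k[x^{\pm1},y^{\pm1}])$ is generated by elementary matrices exactly when
$k$ is a finite prime field.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a reductive group scheme over a commutative ring $R$. A parabolic subgroup $P$ of $G$ is
\emph{strictly proper} if it contains no non-trivial semisimple normal subgroup of $G$. The $R$-points of
the unipotent radicals of $P$ and of an opposite subgroup $P^-$ generate the \emph{elementary subgroup}
$E_P(R)$, which is independent of $P^-$. The coset space
$$K_1^{G,P}(R)=G(R)/E_P(R)$$
is the non-stable $K_1$-functor of $G$ and $P$. One says that $G$ has \emph{isotropic rank $\ge2$} if each
non-trivial semisimple normal subgroup of $G$ contains $(\Gm)^2$. Then $E_P(R)$ is normal and independent
of $P$~\cite{PS}.

From now on $k$ is a field, $n\ge1$, and
$$R=k[x_1^{\pm1},\dots,x_n^{\pm1}],\qquad F=k(x_1,\dots,x_n),\qquad K=k((x_1))\dots((x_n)).$$
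V.~Chernousov, P.~Gille and A.~Pianzola~\cite[p.~316]{ChGP} asked whether the map
\begin{equation}\label{eq:map}
K_1^{G,P}(R)\to K_1^{G,P}(K)
\end{equation}
is injective. They treated some cases with $n=1$ in~\cite{ChGP-Wh}. The best general answer is due to
A.~Stavrova, who proved it in~\cite{St16} for groups with a maximal $R$-torus and showed in~\cite{St21}
that such a torus always exists. Its surjectivity part comes from~\cite[Theorem 14.3]{ChGP}.

\begin{thm}\cite{St16,St21}\label{thm:St}
If $k$ has characteristic $0$ and $G$ has isotropic rank $\ge2$, then~\eqref{eq:map} is injective. It is
bijective if in addition $G$ is semisimple.
\end{thm}

In isotropic rank one the basic example is $\SL_2$, for which injectivity means $\SL_2(R)=E_2(R)$. This
holds for $n=1$. S.~Bachmuth and H.~Mochizuki~\cite{BaMo} disproved it for $n\ge3$ and posed the case $n=2$
as a problem. In 2026 V.~Ionin and A.~Semidetnov~\cite{IS} disproved it for $n=2$ when $k$ has a discrete
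valuation, and P.~Abramenko~\cite{Abr} did so for all $k$ that are not algebraic over a finite field. Both
arguments use valuations on the field of constants, and they leave open every algebraic extension of
$\FF_p$.

Our first result extends Theorem~\ref{thm:St} to all characteristics and to isotropic rank one. Call an
$R$-torus \emph{tame} if it splits over a Galois extension
\begin{equation}\label{eq:tame}
R'=k'[x_1^{\pm1/d},\dots,x_n^{\pm1/d}]
\end{equation}
of $R$, where $k'/k$ is finite Galois and $d$ is invertible in $k$. Call $g\in G(R)$ \emph{null-homotopic}
if $g=h(1)$ for some $h\in G(R[s])$ with $h(0)=1$.

\begin{thm}\label{thm:main}
Let $k$ be any field. Let $G$ be a reductive group over $R$ with a tame maximal $R$-torus and a strictly
proper parabolic subgroup $P$.

(i) The group $G(R)\cap E_P(K)$ consists exactly of the null-homotopic elements.

(ii) If $n=1$ or $G$ has isotropic rank $\ge2$, then~\eqref{eq:map} is injective.

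(iii) If $n\ge3$ and~\eqref{eq:map} is injective, then $G$ has isotropic rank $\ge2$.

(iv) If $G$ is semisimple and the order of its fundamental group is invertible in $k$,
then~\eqref{eq:map} is surjective.
\end{thm}

In characteristic $0$ the assumption on the torus holds automatically, by~\cite[Theorem 1.2]{St21}
and~\cite[2.3]{GiPi}. In positive characteristic tameness cannot be dropped; see Example~\ref{exa:wild}.

Theorem~\ref{thm:main} decides injectivity except for $n=2$ in rank one. Our second result decides this
case for $\SL_2$, where the answer depends on the field. We write $k/\ZZ$ for the quotient of the additive
group of $k$ by the multiples of $1$.

\begin{thm}\label{thm:SL2}
Let $k$ be any field, and let $R=k[x^{\pm1},y^{\pm1}]$.

(i) There is a homomorphism $\varphi\colon\SL_2(R)\to k/\ZZ$, trivial on $E_2(R)$, such that for all
$\lambda\in k$
$$
\varphi\begin{pmatrix}1+\lambda(x-1)(y-1)&-\lambda(x-1)^2\\ \lambda(y-1)^2&1-\lambda(x-1)(y-1)\end{pmatrix}
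=\lambda .
$$

(ii) If $k$ is algebraic over $\FF_p$, then $\ker\varphi=E_2(R)$. Thus $E_2(R)$ is normal, and
$$\SL_2(R)/E_2(R)\cong k/\FF_p .$$
\end{thm}

This completes the solution of the problem of Bachmuth and Mochizuki.

\begin{cor}\label{cor:GE2}
The group $\SL_2(k[x_1^{\pm1},\dots,x_n^{\pm1}])$ is generated by elementary matrices if and only if $n=1$,
or $n=2$ and $k=\FF_p$ for a prime $p$. The group $\SL_2(\FF_q[x^{\pm1},y^{\pm1}])$ is finitely generated
for every finite field $\FF_q$.
\end{cor}

We do not decide the injectivity of~\eqref{eq:map} for general groups of rank one when $n=2$. The related
equality $\SL_2(\ZZ[t^{\pm1}])=E_2(\ZZ[t^{\pm1}])$ is announced in~\cite{Abr} as forthcoming work of
Abramenko and K.-U.~Bux.

Theorem~\ref{thm:main} is proved in \S\ref{sec:main}. It rests on a grading of $G$ that refines the
diagonal argument of~\cite[Lemma 4.1]{St16}. Part (iii) generalizes the leading term obstructions
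of~\cite{BaMo,Chu}. Part (iv) reduces to an anisotropic Levi subgroup as in~\cite{ChGP}, and then uses an
analogue of the congruence theorem for $SK_1$, cf.~\cite{HW}.

Theorem~\ref{thm:SL2} is proved independently in \S\S\ref{sec:bundles}--\ref{sec:SL2}. We let $\GL_2(R)$
act on a product of two trees and regard the vertices as vector bundles, in the manner of Serre~\cite{Se}.
Their splitting type is the codistance of a twin tree~\cite{RT}. The homomorphism $\varphi$ comes from the
residue theorem, and the upper bound on $\SL_2(R)/E_2(R)$ comes from symbols similar to those of Mennicke.

\section{Preliminaries}\label{sec:prel}

\subsection{Results used in the proofs}
Let $H$ be a reductive group over a field $l$. In (F1) and (F2) assume that $H$ has a strictly proper
parabolic subgroup $P$ with a Levi subgroup $L$.

\begin{itemize}
\item[(F1)] The group $E(l)=E_P(l)$ is normal and independent of $P$, and $H(l)=E(l)L(l)$
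\cite[Exp.~XXVI, \S5]{SGA3}, \cite[\S2.1]{St16}. Moreover, $H(l[s])=H(l)E_P(l[s])$. This is~\cite{M}, since
an element trivial at $s=0$ lifts to the simply connected cover of the derived group.

\item[(F2)] If $H$ is semisimple and simply connected, then $E(l)$ is the $\mathcal R$-equivalence class
of $1$, and $H(l)\cap E\bigl(l((t))\bigr)=E(l)$ \cite[7.2, 7.3]{Gil}.

\item[(F3)] If $H$ is anisotropic, then so is $H_{l((t))}$, and $H\bigl(l((t))\bigr)$ is bounded by the
Bruhat--Tits--Rousseau theorem~\cite{Pr}. Being stable under the substitutions $t\mapsto t^N$, this group
equals $H(l[[t]])$.

\item[(F4)] If $G$ is a reductive group of isotropic rank $\ge2$ over a regular domain $B$ containing a
field, then $G(B[s])=G(B)E_P(B[s])$ \cite{St22}.

\item[(F5)] Let $A=\FF_q[x^{\pm1}]$, and let $I$ be a non-zero ideal of $A$. Then $e_{12}(I)$ and
$e_{21}(A)$ generate the group of all $g\in\SL_2(A)$ with $g_{12},\,g_{11}-1,\,g_{22}-1\in I$. This is a
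case of Vaserstein's theorem on Dedekind rings of arithmetic type with infinitely many
units~\cite{Va}; see also~\cite{Li}.
\end{itemize}

\subsection{Gradings}
In the rest of this section $G$ is a reductive $R$-group with a tame maximal torus $T$. Given $m\ge1$, let
$\TT=\Spec k[t_1^{\pm1},\dots,t_n^{\pm1}]$ act on $\Spec R$ through $\iota\colon x_i\mapsto x_it_i^m$.

\begin{lem}\label{lem:grading}
For some $m$ this action lifts to an action on $G$ compatible with the group structure.
\end{lem}
\begin{proof}
Let $T$ split over the ring $R'$ of~\eqref{eq:tame}, and set $\Gamma=\Gal(R'/R)$. If $d$ divides $m$, the
action lifts to $\Spec R'$ and commutes with $\Gamma$. This identifies the twisted root data of
$\iota^*(G,T)$ and $(G,T)_{R[t^{\pm1}]}$. The isomorphisms of pairs that induce this identification form a
torsor under the adjoint torus $\bar T$ \cite[Exp.~XXIV, \S2]{SGA3}, trivialized along $t=1$. Since
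$\Pic R'[t^{\pm1}]=0$, its class lies in
$$H^1\bigl(\Gamma,\bar T(R'[t^{\pm1}])\bigr)=H^1\bigl(\Gamma,\bar T(R')\bigr)\oplus
H^1\bigl(\Gamma,X_*(\bar T_{R'})\bigr)^n .$$
The first component is zero. The second is killed by $t\mapsto t^{|\Gamma|}$. So after enlarging $m$ we get
an isomorphism that is the identity at $t=1$.

The two sides of the cocycle condition for this isomorphism differ by an element of
$\bar T(R[t^{\pm1},t'^{\pm1}])$ that equals $1$ both at $t=1$ and at $t'=1$. This element is $1$, because
the units of $R'[t^{\pm1},t'^{\pm1}]$ are monomials.
\end{proof}

Fix such an action. Then $R[G]$, $\Lie G$ and the exterior powers of $\Lie G$ are $\ZZ^n$-graded, with
$\deg x^a=ma$. Non-zero homogeneous elements of $R$ are units, so every graded $R$-module has a homogeneous
basis.

Set $K'=F((t_1))\dots((t_n))$, and let $\cO'$ be its valuation ring of rank $n$ with residue field $F$. The
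map $\iota$ extends to $K\to K'$, and the action identifies $G_K\otimes_{K,\iota}K'$ with
$G_F\otimes_FK'$. We write $g\mapsto g(t)$ and $v\mapsto v(t)$ for the resulting maps on points and
vectors. The first is a homomorphism $G(K)\to G(K')$, and
\begin{equation}\label{eq:gt}
f\bigl(g(t)\bigr)=t^{-\deg f}\,\iota\bigl(f(g)\bigr),\qquad v(t)=t^{\deg v}v
\end{equation}
for homogeneous $f\in R[G]$ and $v$. If $g\in G(R)$, then $g(t)\in G(R[t^{\pm1}])$ and $g(1)=g$.

\subsection{Graded parabolic subgroups}

\begin{lem}\label{lem:Q}
There are $\TT$-stable opposite parabolic subgroups $Q^\pm=LU^\pm$ of $G$ that are minimal over $F$, and a
$\TT$-invariant central cocharacter $\eta$ of $L$ whose weights are positive on $\Lie U^+$ and negative on
$\Lie U^-$. There are isomorphisms of schemes $\exp\colon\Lie U^\pm\to U^\pm$, equivariant under $\TT$ and
$\eta$, with identity differential at $0$.
\end{lem}
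\begin{proof}
We have $\Spec R=\TT/\mu$ with $\mu=(\mu_m)^n$. So $\TT$-stable subgroups of $G$ correspond to $\mu$-stable
subgroups of the fibre $G_1$ at $x=1$.

View a minimal parabolic subgroup of $G_F$ as a rational section $\xi$ of the scheme of parabolic
subgroups. Then $t\mapsto t\cdot\xi(t^{-1}\cdot1)$ is a $\mu$-equivariant rational map from $\mathbb A^n_k$
to the projective scheme of parabolic subgroups of $G_1$. Such a map is defined in codimension one. We can
therefore restrict it to $t_n=0$, then to $t_{n-1}=0$, and so on. At the origin we get a $\mu$-stable
parabolic subgroup of the same dimension as $\xi$.

Its Levi subgroups form a torsor under its unipotent radical, which is filtered by vector groups with
linear $\mu$-action \cite[Exp.~XXVI, 1.8, 2.1]{SGA3}. As $\mu$ is diagonalizable, one Levi subgroup is
$\mu$-stable. This gives $Q^\pm$ and $L$. Let $\eta$ be the sum of the coroots of the roots of $U^+$.

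Finally, let $I$ be the augmentation ideal of $R[U^\pm]$, and split $I\to I/I^2$ compatibly with both
gradings. The induced map $\operatorname{Sym}(I/I^2)\to R[U^\pm]$ is onto because the $\eta$-weights of $I$
all have the same sign. It is injective for dimension reasons.
\end{proof}

A vector is \emph{bihomogeneous} if it is homogeneous and is a weight vector for $\eta$. Let $S$ be the
maximal split central torus of $L$. Since $R$ is normal, $S_F$ is the maximal split central torus of $L_F$.
Hence $S_F$ is a maximal split torus of $G_F$, and $(L/S)_F$ is anisotropic. Apply (F3) to $L/S$ at
$s=\infty$, and also successively to $t_n,\dots,t_1$. Together with Hilbert's Theorem 90 this gives
\begin{equation}\label{eq:L}
L(F[s])=L(F),\qquad L(K')=\Hom(\TT,S)\cdot L(\cO').
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{The kernel}\label{ssec:kernel}
Let $\rho\colon G^{sc}\to G$ be the simply connected cover of the derived group. We claim that every
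$g\in G(R)\cap E(K)$ lifts to $G^{sc}(R)\cap E(K)$. Lift $g$ to an elementary element
$\tilde g\in G^{sc}(K)$. Over $R'$ the group $\ker\rho$ is diagonalizable, so the torsor $\rho^{-1}(g)$ is
obtained by extracting roots of monomials. In the field
$K\otimes_RR'=k'((x_1^{1/d}))\dots((x_n^{1/d}))$ a root of a monomial is a monomial. Hence $\tilde g$ is
defined over $R'\cap K=R$, as claimed.

The group $G^{sc}$ is a product of $R$-groups that are almost simple over $F$, each with a tame maximal
torus. Applying the above remark on $S$ to these factors, we see that $G$ has isotropic rank $\ge2$ if and
only if all of them have $F$-rank $\ge2$.

Let $w\in\mathbb R^n$ have coordinates linearly independent over $\mathbb Q$. Let $v_w$ be the monomial
valuation of $F$ with $v_w(x^a)=\langle w,ma\rangle$.

\begin{lem}\label{lem:dense}
If $G$ is simply connected, then $E_P(R)$ is $v_w$-dense in $G(R)\cap E(K)$.
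\end{lem}
\begin{proof}
Let $g\in G(R)\cap E(K)$. Then $g(t)\in E(K')$ by (F1). The rational curve
$s\mapsto g\bigl(1+s(t-1)\bigr)$ over $K'$ joins $g$ to $g(t)$. By (F2) we get $g\in E(K')$, and then
$g\in E(F)$.

Each non-zero element of $R$ has a unique term of least valuation, so its inverse is a limit of elements of
$R$. Thus $R$ is dense in $F$. The unipotent radicals of $P$ and $P^-$ are isomorphic as schemes to vector
bundles. Hence $E_P(R)$ is dense in $E_P(F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (i)]
Null-homotopic elements form a group that contains $E_P(R)$, and they lie in $E(K)$ by (F1).

Conversely, let $g\in G(R)\cap E(K)$. We may assume that $G$ is simply connected. Choose finitely many
homogeneous generators $f_j$ of the $R$-algebra $R[G]$ that vanish at $1$. By Lemma~\ref{lem:dense},
$g=eh$ with $e\in E_P(R)$ and $v_w(f_j(h))>\langle w,\deg f_j\rangle$ for all $j$. These are finitely many
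strict linear inequalities in $w$, so they also hold for some $w\in\ZZ^n$. By~\eqref{eq:gt}, the element
$h(s^{w_1},\dots,s^{w_n})$ then lies in $G(R[s])$. It equals $1$ at $s=0$ and $h$ at $s=1$.
\end{proof}

\subsection{One variable}
Part (ii) asserts that $G(R)\cap E(K)=E_P(R)$. In isotropic rank $\ge2$ this follows from (i) and (F4). By
\S\ref{ssec:kernel}, it remains to prove the next lemma.

We use the following standard facts on an almost simple $F$-group of $F$-rank one. Its proper parabolic
$F$-subgroups are conjugate, and any two distinct ones are opposite. Those different from $Q^+$ form one
orbit under $U^+(F)$, and likewise with the signs reversed. Set $V=\bigwedge^{\dim U^+}\Lie G$. Let
$e^\pm\in V$ be bihomogeneous generators of the top exterior powers of $\Lie U^\pm$. Their $\eta$-weights
are $\pm N$ with $N>0$, and $Q^\pm(F)$ is the stabilizer of the line $Fe^\pm$.

\begin{lem}
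Let $n=1$, and let $G$ be simply connected and almost simple of rank one over $F$. Then
$G(R)\cap E(K)=E_P(R)$.
\end{lem}
\begin{proof}
Fix an irrational number $r$. Treating $s^r$ as a new variable, set
$$g\s=\eta(s^r)\,g(s)\,\eta(s^{-r}),\qquad v\s=\eta(s^r)\,v(s)$$
for $g\in G(F)$ and $v\in V_F$. Let $\|v\|\in\mathbb R$ be the highest exponent in the expansion of $v\s$
at $s=\infty$. Let $G_+\subseteq G(R)$ and $G_-\subseteq G(F)$ be the groups of those $g$ for which $g\s$
specializes to $1$ at $s=0$ and at $s=\infty$ respectively. Then $G_+$ preserves the lowest term of $v\s$,
and $G_-$ preserves $\|v\|$.

Expanding coefficients at $x_1=\infty$, we can write any weight vector of $\Lie U^\pm_F$ as $X_1+X_2$ with
$\exp X_1\in G_+$ and $\exp X_2\in G_-$. The exponent $0$ does not occur, since $r$ is irrational. In
exponential coordinates the group law is additive on the components of least absolute weight. Induction on
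this weight gives
\begin{equation}\label{eq:U}
U^\pm(F)=\bigl(U^\pm(R)\cap G_+\bigr)\bigl(U^\pm(F)\cap G_-\bigr).
\end{equation}

Let $I$ be the group generated by the two groups $U^\pm(R)\cap G_+$. We claim that the $I$-orbit of any
$v\in V\cap F^\times G(F)e^+$ meets $Fe^+\cup Fe^-$. On this orbit $\|\cdot\|$ is bounded below and takes
values in finitely many cosets of $\ZZ$. So we may assume that $\|v\|$ is minimal.

Suppose that $v\notin Fe^+\cup Fe^-$. Then $v=u\cdot fe^-$ with $u\in U^+(F)$ and $f\in F^\times$. Write
$u=u_1u_2$ as in~\eqref{eq:U}. We get $\|v\|\le\|u_1^{-1}v\|=\|fe^-\|$. Since $fe^-$ is a weight component
of $v$, equality holds, and so $\|v\|\in\ZZ-rN$. By symmetry $\|v\|\in\ZZ+rN$. This contradiction proves
the claim.

The claim shows that $P$ is conjugate to $Q^+$ or $Q^-$ under $I$. Hence $E_P(R)=E_{Q^+}(R)$. By
Lemma~\ref{lem:dense} with $w=1$, it now suffices to show that every $h\in G_+$ lies in $E_{Q^+}(R)$.
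Choose $i\in I$ with $ihe^+\in Fe^+\cup Fe^-$. Comparing lowest terms, we see that $ihe^+\in Fe^+$. Thus
$ih=h'u$ with $h'\in L(R)$ and $u\in U^+(R)$. The projection $Q^+\to L$ is equivariant, so $h'\in G_+$.
This means that $h'(s)\in L(R[s])$ and $h'(0)=1$. By~\eqref{eq:L} we have $h'=1$.
\end{proof}

\subsection{Three or more variables}
Part (iii) follows from the next lemma, applied to a factor of $G^{sc}$ of $F$-rank one. Indeed, the image
in $G(R)$ of the element $g$ below lies in $E(K)$, and it cannot lie in $E_P(R)$.

\begin{lem}
Let $n\ge3$, and let $G$ be simply connected and almost simple of rank one over $F$. There is
$g\in G(R)\cap E(F)$ such that $gPg^{-1}$ is not conjugate to $P$ under $E_P(R)$.
\end{lem}
\begin{proof}
Choose non-zero bihomogeneous $X\in\Lie U^+$ and $Y\in\Lie U^-$. Let $X$ have degree $a$ and weight $j$.
In this proof we set
$$g\s=\eta(s^{-a_n})\,g(1,\dots,1,s^j)\,\eta(s^{a_n}),$$
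and similarly for vectors and subgroups. This action fixes $X$, $x_1$ and $x_2$. For a proper parabolic
$F$-subgroup $P_1$, let $\bar P_1$ be the specialization of $P_1\s$ at $s=\infty$. Call $P_1$
\emph{regular} if the line in $V_F$ determined by its unipotent radical contains a unimodular vector of $V$.

Let $P_1,P_2$ be opposite parabolic $R$-subgroups with $\bar P_1\ne\bar P_2$. We show that $\bar P_1$ is
regular. Let $e_1$ and $e_2$ generate the top exterior powers of $\Lie U_{P_1}$ and $\Lie P_2$. Let
$\bar e_i$ be the leading coefficient of the Laurent polynomial $e_i\s$. As $\bar P_1$ and $\bar P_2$ are
opposite, $\bar e_1\wedge\bar e_2\neq0$. So this product is the leading coefficient of $(e_1\wedge e_2)\s$,
which is a power of $s$ times a generator of $\det\Lie G$. Hence $\bar e_1$ is unimodular.

Any $E_P(R)$-conjugate $P_1$ of $P$ is joined to $P$ by a chain of parabolic $R$-subgroups in which
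consecutive members are opposite. Therefore $\bar P_1$ is either regular or equal to $\bar P$. We construct
$g$ for which $P_1=gPg^{-1}$ has neither property.

Let $b=x_2-1$, let $c$ be $x_1-1$ or $x_1-1+b$, and set $u=\exp(cX/b)$ and $Q'=uQ^-u^{-1}$. The two
choices of $c$ give different subgroups, so we can assume that $Q'\ne\bar P$. We have
$ue^-=\sum_{i=0}^J(c/b)^iv_i$, where the $v_i$ are bihomogeneous of distinct weights, $J\ge1$, and
$v_0,v_J\ne0$. The coordinates of $b^Jue^-$ generate an ideal between $(b^J,c^J)$ and $(b,c)$. This ideal
is not principal, so $Q'$ is not regular.

Set $g=u\exp\bigl((bx_n)^MY\bigr)u^{-1}\in E(F)$. For large $M$ we have $g\in G(R)$, and the element
$h=\exp\bigl((bx_n)^MY\bigr)\s$ has a pole at $s=\infty$. Since $u^{-1}\bar Pu$ is opposite to $Q^-$, the
group $u^{-1}P\s u$ is the conjugate of $Q^+$ by some $h'\in U^-(F[[s^{-1}]])$. The product $hh'$ has a
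pole. So the conjugate of $Q^+$ by $hh'$ specializes to a subgroup not opposite to $Q^-$, that is, to
$Q^-$. Thus $\bar P_1=Q'$.
\end{proof}

\subsection{Surjectivity}
Let $L_+$ be the group of all $h\in L(K)$ such that $h(t)$ lies in $L(\cO')$ and reduces to $1$. Since
$G(K)=L(K)E(K)$, part (iv) follows from the next two lemmas.

\begin{lem}
One has $L(K)=L(R)L_+$.
\end{lem}
\begin{proof}
Let $h\in L(K)$. By~\eqref{eq:L}, $h(t)=\chi(t)h'$ with $\chi\in\Hom(\TT,S)$ and $h'\in L(\cO')$. Let
$h_0\in L(F)$ be the reduction of $h'$. The algebra $R[L]$ is spanned by homogeneous functions $f$ that
transform by a character $\omega$ under translation by $S$. For such $f$ we have
$f(h')=t^{-a}\iota(f(h))$ with $a=\deg f+\omega\circ\chi$. Hence $f(h_0)$ lies in $R$ and is homogeneous
of degree $a$. Thus $h_0\in L(R)$ and $h_0(t)=\chi(t)h_0$, so that $h_0^{-1}h\in L_+$.
\end{proof}

\begin{lem}
Under the assumptions of (iv), $L_+\subseteq E(K)$.
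\end{lem}
\begin{proof}
Let $\pr$ denote the projection $U^-LU^+\to L$, and also its differential. Let $M_0\subseteq\Lie L_F$ be
spanned by the vectors $\pr\bigl(\Ad(\exp X)Y\bigr)$, where $X\in\Lie U^\pm$ and $Y\in\Lie U^\mp$ are
bihomogeneous. The space $M=\Lie U^-_F\oplus M_0\oplus\Lie U^+_F$ is stable under all such $\exp X$. These
elements generate a Zariski dense subgroup of $G_F$, since $X$ can be multiplied by any monomial and $Q^+$
is strictly proper. So $M$ is $G_F$-stable, and in particular an ideal.

Over $\bar F$ every root is conjugate under the Weyl group to a dominant root, which is a root of $U^+$.
Hence $M_{\bar F}$ contains all root vectors and all coroots. By the assumption on the fundamental group,
$M=\Lie G_F$. Thus there are vectors $Z_i=\pr\bigl(\Ad(\exp X_i)Y_i\bigr)$, $1\le i\le r$, that form a
basis of $\Lie L_F$. Set
$$\psi_i(s)=\pr\bigl(\exp(X_i)\exp(sY_i)\exp(X_i)^{-1}\bigr),\qquad
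\Psi(s_1,\dots,s_r)=\psi_1(s_1)\cdots\psi_r(s_r).$$
The values of $\Psi$ at $K$-points of its domain lie in $E(K)$.

If $X_i$ has degree $a$ and weight $j$, conjugation by $\eta(t^{-a/j})$ takes $X_i(t)$ back to $X_i$ and
does not affect $\pr$. It follows that $Z_i$ is homogeneous of some degree $z_i$, and that
$\psi_i(s)(t)=\psi_i(t^{z_i}\iota(s))$. So the $Z_i$ form an $R$-basis of $\Lie L$, the map $\Psi$ is
\'etale along the zero section, and it is graded if we put $\deg s_i=-z_i$.

Choose homogeneous \'etale coordinates $f_1,\dots,f_r$ of $L$ along the unit section. The formal inverse
of $\Psi$ is given by power series $s_i=\sum_\nu c_{i\nu}f^\nu$, $c_{i\nu}\in R$, all of whose terms are
homogeneous of degree $-z_i$. Let $h\in L_+$. The elements $f_j(h(t))$ lie in the maximal ideal of $\cO'$.
Since $K'$ is the field of series with well-ordered support in the lexicographically ordered $\ZZ^n$, they
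can be substituted into any power series (Neumann's lemma). We obtain $s'_i\in\cO'$ with $\Psi(s')=h(t)$.
By~\eqref{eq:gt} each term of $s_i'$ lies in $t^{z_i}\iota(K)$, and hence so does $s_i'$. Writing
$s_i'=t^{z_i}\iota(s_i)$, we get $h=\Psi(s)\in E(K)$.
\end{proof}

\begin{exa}\label{exa:wild}
Let $\operatorname{char}k=p$ and $n=1$. The ring $B=k[z,(z^p-z)^{-1}]$ is finite \'etale over $R$ via
$x_1^{-1}=z^p-z$, and $B\otimes_RK=k((z^{-1}))$. Let $G$ be the Weil restriction of $\PGL_{e,B}$, where
$e\ge3$ is prime to $p$. It has a maximal torus and isotropic rank $\ge2$. The unit $1-z^{-1}$ is an $e$-th
power in $k((z^{-1}))$ but not in $B$. So $\diag(1-z^{-1},1,\dots,1)$ lies in $E(K)$ but not in $E_P(R)$,
and~\eqref{eq:map} is not injective.
\end{exa}

\section{Vector bundles on the projective line over $k[x^{\pm1}]$}\label{sec:bundles}

From now on $A=k[x^{\pm1}]$ and $R=A[y^{\pm1}]$.

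\subsection{Modifications}
Let $B$ be a noetherian factorial domain. A \emph{bundle over $B$} is a pair
$\cE=(\Lambda_0,\Lambda_\infty)$ of lattices $\Lambda_0=g_0B[y]^2$ and
$\Lambda_\infty=g_\infty B[y^{-1}]^2$, where $g_0,g_\infty\in\GL_2(B[y^{\pm1}])$. It defines a rank two
vector bundle on $\PP^1_B$. We consider each lattice up to powers of $y$, so this vector bundle is defined
up to twist. We call $\cE$ \emph{even} or \emph{odd} according to the parity of its degree.

The letters $v$ and $w$ will always denote unimodular vectors in the fibres $M_0=\Lambda_0/y\Lambda_0$ and
$M_\infty=\Lambda_\infty/y^{-1}\Lambda_\infty$ respectively. Replacing $\Lambda_0$ by the preimage of $Bv$
gives the \emph{$0$-neighbour} $\cE(v)$ of $\cE$. The \emph{$\infty$-neighbour} $\cE(w)$ is defined in the
same way, and $\cE(v,w)$ is the result of both operations. Both neighbour relations are symmetric.

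For $\fp\in\Spec B$, write the restriction of $\cE$ to the projective line over the residue field as
$\cO(a)\oplus\cO(b)$ with $a\ge b$, and set $\delta_\fp(\cE)=a-b$. If $\delta_\fp(\cE)=0$, all neighbours
have $\delta_\fp=1$. Suppose that $\delta=\delta_\fp(\cE)\ge1$. Call $v$ or $w$ \emph{ascending at $\fp$}
if it spans the fibre of $\cO(a)$. The neighbour is then $\cO(a)\oplus\cO(b-1)$. Any other vector spans the
fibre of some complement $\cO(b)$, and the neighbour is $\cO(a-1)\oplus\cO(b)$. Consequently,
\begin{equation}\label{eq:square}
\delta_\fp\bigl(\cE(v,w)\bigr)=\delta+2,\quad\delta,\quad\text{or}\quad|\delta-2|
\end{equation}
according as two, one, or none of $v,w$ are ascending.

If $\cE$ is even, twist it to degree $-2$, and let $\tau(\cE)\in B$ generate the $0$-th Fitting ideal of
$H^1(\PP^1_B,\cE)$. The next proof shows that this ideal is principal. The element $\tau(\cE)$ is defined
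up to a unit and commutes with base change. It lies in $\fp$ if and only if $\delta_\fp(\cE)\ge2$. We write
$\doteq$ for equality up to a unit.

\begin{lem}\label{lem:beta}
For even $\cE$ there is a bilinear form $\beta\colon M_0\times M_\infty\to B$ such that
$\tau(\cE(v,w))\doteq\beta(v,w)$ and $\det\beta\doteq\tau(\cE)^2$.
\end{lem}
\begin{proof}
Twist $\cE$ to degree $0$, and let $C$ be the divisor $y=1$. For large $N$ we have $H^1(\cE(NC))=0$, and
$M=H^0(\cE(NC))$ is projective of rank $2N+2$. Let $\pi\colon M\to B^{2N}$ take polar parts along $C$. For
linear forms $\xi,\zeta$ on $M_0\oplus M_\infty$, let $\omega(\xi,\zeta)$ be the determinant of
$(\pi,\xi,\zeta)\colon M\to B^{2N+2}$ with respect to a fixed generator of $\det M$.

If $(\xi,\zeta)$ maps $M_0\oplus M_\infty$ onto $B^2$, the cokernel of $(\pi,\xi,\zeta)$ is $H^1$ of the
subsheaf $\xi=\zeta=0$ of $\cE$. So $\beta(v,w)=\omega(v\wedge-,\,w\wedge-)$ has the first property. For
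bases $\xi,\xi'$ of $M_0^*$ and $\zeta,\zeta'$ of $M_\infty^*$ we likewise get
$\omega(\xi,\xi')\doteq\omega(\zeta,\zeta')\doteq\tau(\cE)$. The second property is now the Pl\"ucker
relation
$$\omega(\xi,\zeta)\omega(\xi',\zeta')-\omega(\xi,\zeta')\omega(\xi',\zeta)
=\omega(\xi,\xi')\omega(\zeta,\zeta').\qedhere$$
\end{proof}

\subsection{The complex of bundles}
Take $B=A$. The classes of lattices $\Lambda_0$ form a graph $\cT_0$ under the neighbour relation.
Extension of scalars to $k(x)[y]_{(y)}$ maps it to the Bruhat--Tits tree~\cite[II.1]{Se}. This map is
injective because $R\cap k(x)[y]_{(y)}=A[y]$. It is bijective on neighbours because
$\PP^1(A)=\PP^1(k(x))$. Hence it is an isomorphism. The same holds at infinity.

Thus the bundles over $A$ are the vertices of a product of trees $\cX=\cT_0\times\cT_\infty$, on which
$\GL_2(R)$ acts. Let $o=(A[y]^2,A[y^{-1}]^2)$. Let $\Delta(\cE)$ be the maximum of $\delta_\fm(\cE)$ over
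the maximal ideals $\fm$ of $A$. It is finite, since a splitting over $k(x)$ extends to some $A[1/f]$. Let
$\cX_N$ be the full subcomplex on the vertices with $\Delta\le N$. A vertex is \emph{trivial} if
$\Delta=0$, and \emph{good} if $\Delta=1$.

\begin{lem}\label{lem:down}
Every vertex $\cE$ has vectors $v^*$ and $w^*$ that are ascending at no maximal ideal.
\end{lem}
\begin{proof}
Choose a basis $e_1,e_2$ of $M_0$, with $e_1$ ascending at the generic point if $\delta_{(0)}(\cE)\ge1$.
Outside a fixed finite set of maximal ideals, no vector $e_2+re_1$ is ascending. Each of the remaining
ideals excludes at most one residue class of $r$. Now use the Chinese remainder theorem. The argument for
$w^*$ is the same.
\end{proof}

\begin{lem}\label{lem:conn}
The complex $\cX_2$ is connected.
\end{lem}
\begin{proof}
Join two of its vertices by an edge path in $\cX$. Suppose that the maximum of $\Delta$ on the path is
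$N\ge3$, attained at $\cE$. By parity, the two adjacent vertices of the path lie in $\cX_{N-1}$. It is
enough to join them within $\cX_{N-1}$.

The vertices $\cE(v^*)$ and $\cE(w^*)$ lie in $\cX_{N-1}$. Let $\cE(v)\in\cX_{N-1}$. We check that
$\delta_\fm(\cE(v,w^*))\le N-2$ for all $\fm$. If $\delta_\fm(\cE)=N$, then neither vector is ascending,
and~\eqref{eq:square} applies. If $1\le\delta_\fm(\cE)\le N-2$, then~\eqref{eq:square} applies because
$w^*$ is not ascending. If $\delta_\fm(\cE)=0$, then $N\ge4$ and the bound is clear.

So $\cE(v)$ is joined to $\cE(w^*)$ in $\cX_{N-1}$. In particular, so is $\cE(v^*)$. By symmetry every
$\cE(w)\in\cX_{N-1}$ is joined to $\cE(v^*)$ in $\cX_{N-1}$.
\end{proof}

\begin{lem}\label{lem:pi0}
The map $g\mapsto go$ induces a bijection from $\SL_2(R)/E_2(R)$ onto the set $\Pi$ of connected components
of $\cX_1$.
\end{lem}
\begin{proof}
The trivial vertices form the $\GL_2(R)$-orbit of $o$, and the stabilizer of $o$ is $y^\ZZ\GL_2(A)$. By
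Lemma~\ref{lem:down} each good vertex has a trivial neighbour. So $\GL_2(R)$ is transitive on $\Pi$.

Let $H$ be generated by $\GL_2(A)$ and $d=\diag(1,y)$. Since $A$ is Euclidean, $H$ is the product of
$E_2(R)$ and the diagonal group, and $\GL_2(R)/H=\SL_2(R)/E_2(R)$. The neighbours of $o$ are the
$\GL_2(A)$-translates of $z=(dA[y]^2,A[y^{-1}]^2)$ and of $d^{-1}z$. The trivial neighbours of $z$ come from
the nowhere ascending vectors. They are $e_{12}(ry^{-1})o$ and $e_{12}(r)do$ with $r\in A$. It follows that
$H$ preserves the component of $o$, and, by induction on the distance, that all trivial vertices of this
component lie in $Ho$. Hence $H$ is the stabilizer of this component.
\end{proof}

\subsection{Neighbours in $\cX_2$}\label{ssec:links}
Let $z$ be a good vertex, twisted to degree $-1$. Then $H^1(z)=0$, and $H^0(z)$ is generated by a nowhere
vanishing section $e$. The cohomology sequence gives
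\begin{equation}\label{eq:odd}
\tau(z(v))\doteq v\wedge e(0),\qquad \tau(z(w))\doteq w\wedge e(\infty).
\end{equation}
In particular, $z$ has both $0$-neighbours and $\infty$-neighbours with any prescribed $\tau$.

Now let $\cE\in\cX_2$ be even, and set $c=\tau(\cE)$. If $c\in\fm$, then by~\eqref{eq:square} we have
$\beta(v,w)\notin\fm$ exactly when neither vector is ascending at $\fm$. So $\beta$ is non-zero modulo every
maximal ideal. By Lemma~\ref{lem:beta} its Smith normal form is
\begin{equation}\label{eq:smith}
\beta(v,w)=aa'+c^2bb',\qquad v=(a,b),\quad w=(a',b').
\end{equation}
The vertex $\cE(v)$ is good if and only if $a$ is coprime to $c$, and similarly for $\cE(w)$.

If $c=0$, then $\cE(v,w)$ is trivial whenever $\cE(v)$ and $\cE(w)$ are good. So all good neighbours of
$\cE$ lie in one component of $\cX_1$.

If $c\ne0$, let $A_c$ be the quotient of $(A/c^2A)^\times$ by the image of $A^\times$. Define the
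\emph{class} of a good neighbour of $\cE$ by $\cl\cE(v)=a^{-1}\in A_c$ and $\cl\cE(w)=a'\in A_c$. Every
class contains neighbours of both kinds, and
\begin{equation}\label{eq:cl}
\cl\cE(w)\,/\cl\cE(v)=\tau\bigl(\cE(v,w)\bigr)\quad\text{in }A_c .
\end{equation}
In particular, ratios of classes do not depend on the chosen bases.

\begin{lem}\label{lem:class}
If $k$ is finite, good neighbours of $\cE$ of the same class lie in the same component of $\cX_1$.
\end{lem}
\begin{proof}
Form a graph on the good neighbours by joining $\cE(v)$ and $\cE(w)$ when $\beta(v,w)$ is a unit. Joined
vertices have the same class and a common trivial neighbour. By~\eqref{eq:smith} each good $\cE(w)$ is
joined to some good $\cE(v)$. So it suffices to connect, in this graph, any two $0$-neighbours of the same
class.

The group $\Gamma=\{g\in\GL_2(A):g_{12}\in c^2A\}$ acts on $M_0$. It also acts on $M_\infty$ so as to
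preserve $\beta$, and hence it acts on the graph. It is transitive on the good $0$-neighbours. Let
$\Gamma'$ be the kernel of the homomorphism $\Gamma\to A_c$, $g\mapsto g_{11}$. Its orbits on the good
$0$-neighbours are the classes.

By (F5), $\Gamma'$ is generated by $e_{12}(c^2A)$, $e_{21}(A)$ and the diagonal matrices. Each of these
fixes an end of the edge given by $v=(1,0)$, $w=(1,0)$. So $\Gamma'$ preserves the component of this edge.
Being normal in $\Gamma$, it preserves every component of the graph.
\end{proof}

\section{Proof of Theorem~\ref{thm:SL2}}\label{sec:SL2}

\subsection{The homomorphism $\varphi$}
Write $\ell(f)=xf^{-1}\,\partial f/\partial x$. For $f\in k(x)^\times$ the function $\ell(f)$ is regular at
$0$ and $\infty$ and takes integer values there. The residue theorem therefore gives
\begin{equation}\label{eq:res}
\sum_{\alpha\in\bar k^\times}\Res_\alpha\,\ell(f)\ell(g)\frac{dx}x\in\ZZ\cdot1
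\qquad\text{for all }f,g\in k(x)^\times .
\end{equation}
For coprime non-zero $c,m\in A$ set
$$\sigma(c,m)=\sum_{\alpha\in\bar k^\times,\ c(\alpha)=0}\ord_\alpha(c)\,\ell(m)(\alpha)\in k/\ZZ .$$
The sum is the trace of $\ell(m)$ on $A/cA$, so it does lie in $k$. The map $\sigma(c,-)$ induces a
homomorphism $A_c\to k/\ZZ$, and $\sigma(c,m)=-\sigma(m,c)$ by~\eqref{eq:res}.

An edge path in $\cX_2$ alternates between good and even vertices. To a passage $z,\cE,z'$ through an even
vertex we assign
$$\sigma\bigl(\tau(\cE),\,\cl z'/\cl z\bigr)\in k/\ZZ$$
if $\tau(\cE)\ne0$, and $0$ otherwise. The \emph{holonomy} of a path between good vertices is the sum over
its passages. It is $\GL_2(R)$-invariant and compatible with extension of $k$. It vanishes on paths in
$\cX_1$.

\begin{lem}\label{lem:hol}
Every closed path in $\cX_2$ has holonomy $0$.
\end{lem}
\begin{proof}
For the boundary of a square this is the antisymmetry of $\sigma$. A general closed path need not bound
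inside $\cX_2$, so we fill it in $\cX$ and move the filling into general position. We may assume that $k$
is algebraically closed.

\emph{Step 1: corners.} A \emph{corner} is a triple $\kappa=(\cE,\cE(v),\cE(w))$ with $\cE$ even. Let
$\partial\kappa$ be the path $\cE(v),\cE,\cE(w)$, viewed as a $1$-chain. Each square has two corners
$\kappa$ and $\kappa^*$, and its boundary is $\partial\kappa+\partial\kappa^*$.

Replace the passages through vertices with $\tau=0$ by paths in $\cX_1$. Split each passage between two
neighbours of the same kind by a detour to a good neighbour of the other kind. The holonomy is unchanged,
and the path now defines a chain $\sum_i\nu_i\,\partial\kappa_i$ with $\nu_i=\pm1$. Let $c_i\ne0$ and
$c_i^*$ be the values of $\tau$ at the even vertices of $\kappa_i$ and $\kappa_i^*$. They are coprime.
By~\eqref{eq:cl} the holonomy is $\sum_{\alpha\in k^\times}h_\alpha$, where
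$$h_\alpha=\sum_{i:\ c_i(\alpha)=0}\nu_i\Res_\alpha\ell(c_i)\ell(c_i^*)\frac{dx}x .$$

Choose a product $\mathcal Y$ of finite subtrees that contains the path and $o$. It is contractible, so
there are integers $n_\square$, indexed by its squares, such that the combination of corners
\begin{equation}\label{eq:chain}
\sum_\square n_\square(\kappa_\square+\kappa^*_\square)-\sum_i\nu_i\kappa_i
\end{equation}
is killed by $\partial$. For an even vertex $\cE$, let $n^\cE_{vw}$ be the coefficient of
$(\cE,\cE(v),\cE(w))$ in~\eqref{eq:chain}. Each edge has exactly one even end, so all row and column sums
of the matrix $(n^\cE_{vw})$ vanish.

\emph{Step 2: deformation.} Let $B=A[\varepsilon_1,\dots,\varepsilon_r]$, with one variable for each edge
of the two subtrees. Going away from $o$, the lattices of the first subtree are obtained by steps
$g\mapsto g\gamma\diag(1,y)$ with $\gamma\in\GL_2(A)$. Replace each step by
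$g\mapsto g\gamma\,e_{21}(\varepsilon_j)\diag(1,y)$, where $\varepsilon_j$ is the variable of that edge. Do
the same at infinity. This lifts each vertex $\cE$ of $\mathcal Y$ to a bundle $\tilde\cE$ over $B$ that
specializes to $\cE$ at $\varepsilon=0$. Neighbours lift to neighbours.

For each $\tilde\cE$ and each $N\ge2$, the locus $\{\delta\ge N\}$ has codimension $\ge N-1$ in $\Spec B$.
We prove this by induction on the distance from $o$. After a step, this locus lies in the union of the
previous locus $\{\delta\ge N+1\}$ and the part of the previous locus $\{\delta=N-1\}$ where the vector
$\gamma(1,\varepsilon_j)^T$ is ascending. The previous bundle does not depend on $\varepsilon_j$, and at
most one value of $\varepsilon_j$ gives an ascending vector. This completes the induction.

Hence $\tau_\cE:=\tau(\tilde\cE)\ne0$ for all even $\cE$, and $\delta_\fp\le2$ on all of $\mathcal Y$ for
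every prime $\fp\subset B$ of height one. Fix representatives $\tau_\cE\in B$, and normalize $c_i,c_i^*$ to
be specializations of these. By Lemma~\ref{lem:beta} and Step 1,
$$\prod_{v,w}\tau_{\cE(v,w)}^{\,n^\cE_{vw}}=u_\cE\,\chi_\cE ,$$
where $u_\cE\in B^\times=A^\times$, and $\chi_\cE$ is a product of cross-ratios
$$\frac{\beta(v,w)\beta(v',w')}{\beta(v,w')\beta(v',w)}$$
formed for $\tilde\cE$ and its neighbours in $\mathcal Y$.

Suppose that $\tau_\cE$ lies in a prime $\fp$ of height one. Then $\delta_\fp(\tilde\cE)=2$, and none of
the vectors involved is ascending at $\fp$. So all $\tau_{\cE(v,w)}$ are units of $B_\fp$. Since
$\det\beta\doteq\tau_\cE^2$, we get $\chi_\cE\in1+\tau_\cE^2B_\fp$. Therefore
\begin{equation}\label{eq:reg}
\ell(\tau_\cE)\,\ell(\chi_\cE)\in B_\fp .
\end{equation}

\emph{Step 3: residues.} Let $\tau_\square,\tau_\square^*$ be the elements $\tau_\cE$ for the two even
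vertices of a square. Let $\tilde c_i,\tilde c_i^*$ be those that lift $c_i,c_i^*$. For
$\alpha\in k^\times$ set
$$q_\alpha=\sum_\square n_\square\ell(\tau_\square)\ell(\tau^*_\square)
-\sum_{i:\ c_i(\alpha)=0}\nu_i\,\ell(\tilde c_i)\ell(\tilde c_i^*)
-\sum_\cE\ell(u_\cE)\ell(\tau_\cE).$$
Let $\mathfrak n=(x-\alpha,\varepsilon_1,\dots,\varepsilon_r)$, and let $\fp\subseteq\mathfrak n$ have
height one. The second sum includes every $i$ with $\tilde c_i\in\fp$, and the $\tilde c_i^*$ occurring in
it are units at $\mathfrak n$. Collecting the terms with a pole at $\fp$, we find
$$q_\alpha\equiv\sum_{\cE:\ \tau_\cE\in\fp}\ell(\tau_\cE)\ell(\chi_\cE)\pmod{B_\fp}.$$
By~\eqref{eq:reg} and the normality of $B$, we conclude that $q_\alpha\in B_{\mathfrak n}$.

For $0\neq f\in B$, let $\bar f\in A$ be the coefficient of its lexicographically lowest monomial in the
$\varepsilon_j$. The corresponding valuation ring has residue field $k(x)$. It contains $\ell(f)$, whose
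residue is $\ell(\bar f)$. It also contains $B_{\mathfrak n}$, whose image is $A_{(x-\alpha)}$. So the
image of $q_\alpha$ in $k(x)$ is regular at $\alpha$. Both $\ell(u_\cE)$ and
$\Res_\alpha\ell(\bar\tau_\cE)\,dx/x$ are integers. Hence
$$h_\alpha\equiv\sum_\square n_\square\Res_\alpha\ell(\bar\tau_\square)\ell(\bar\tau^*_\square)\frac{dx}x
\pmod\ZZ .$$
Summing over $\alpha$ and using~\eqref{eq:res}, we obtain the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SL2} (i)]
By Lemmas~\ref{lem:conn} and~\ref{lem:hol}, there is a function $\Phi$ on the good vertices such that every
path in $\cX_2$ from $z$ to $z'$ has holonomy $\Phi(z')-\Phi(z)$. By invariance,
$\varphi(g)=\Phi(gz)-\Phi(z)$ is independent of $z$. Thus $\varphi$ is a homomorphism. It is trivial on
$E_2(R)$ by Lemma~\ref{lem:pi0}.

Let $g$ be the matrix in the statement, and set $a=x-1$, $b=y-1$. Let $\cE=(A[y]^2,\Lambda_\infty)$, where
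$\Lambda_\infty$ has basis $f_1=(a,y)$, $f_2=(y^{-1},0)$. We have
$$(a,b)=(1-y^{-1})f_1+af_2,\quad gf_1=f_1-\lambda a\cdot(a,b),\quad gf_2=f_2+\lambda(1-y^{-1})\cdot(a,b).$$
So $g$ fixes $\cE$. The $\infty$-neighbour $z=\cE(f_2)$ is good, with section $e=(0,1)=y^{-1}f_1-af_2$.
Apply~\eqref{eq:odd} to $z$. It shows that $\tau(\cE)\doteq a$, and that $\tau(\cE(v,f_2))$ is the first
coordinate of $v$. On $M_0$ the matrix $g$ sends $(1,0)$ to $(1-\lambda a,\lambda)$. By~\eqref{eq:cl},
$$\varphi(g)=-\sigma(a,1-\lambda a)=\lambda .\qedhere$$
\end{proof}

\subsection{Symbols over a finite field}
Let $k=\FF_q$ have characteristic $p$. Let $c,m\in A$ be coprime and non-zero, and let $z$ be a good
vertex. Choose a $0$-neighbour $\cE$ of $z$ with $\tau\doteq c$ and an $\infty$-neighbour $\cE'$ with
$\tau\doteq m$. The fourth vertex $z'$ of their square is good by~\eqref{eq:square}. By~\eqref{eq:cl},
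\begin{equation}\label{eq:sym}
\cl z'=m\cdot\cl z\ \text{ at }\cE,\qquad \cl z'=c^{-1}\cdot\cl z\ \text{ at }\cE'.
\end{equation}
By Lemma~\ref{lem:class}, the component of $z'$ depends neither on $\cE'$ nor on $\cE$. Denote it by
$[c,m](z)\in\Pi$. For fixed $c$ it depends only on the class of $m$ in $A_c$. For fixed $m$ it depends only
on the class of $c$ in $A_m$.

Call a good vertex \emph{positive} if its coordinate in $\cT_0$ is at odd distance from that of $o$. The
positive neighbours of an even vertex are either all its good $0$-neighbours or all its good
$\infty$-neighbours.

\begin{lem}
For positive $z$, the component $[c,m](z)$ depends only on the component of $z$.
\end{lem}
\begin{proof}
Take a non-positive good vertex. It has trivial neighbours of both kinds, and any two of different kinds
span a square whose fourth vertex is positive. So positive vertices in one component of $\cX_1$ are joined
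by a path of positive and trivial vertices. It suffices to show that $[c,m]$ is constant on the positive
neighbours of a trivial vertex $\cE$. By the symmetry between $0$ and $\infty$, we may assume that these
are the vertices $\cE(w)$. Choose bases in which $\beta(v,w)=\det(v,w)$.

Choose $c_1,c_2\equiv c\pmod{m^2}$, coprime to each other and to $x-1$. Suppose that
\begin{equation}\label{eq:rel}
\det(v,w_1)\doteq\det(v,w_2)\doteq c_j\quad\text{for some $v$ and some $j$.}
\end{equation}
The vertex $\cE(v,w_i)$ has $\tau\doteq c_j$. Its $0$-neighbour $\cE(w_i)$ and its $\infty$-neighbour
$\cE(v)$ have the same class, because $\cE$ is trivial. Take $m'\ne0$ with $mm'\equiv1\pmod{c_j^2}$.
Then~\eqref{eq:sym} and Lemma~\ref{lem:class} give
$$[c,m]\bigl(\cE(w_i)\bigr)=[c_j,m]\bigl(\cE(w_i)\bigr)=[m',c_j]\bigl(\cE(v)\bigr),$$
which is independent of $i$.

It remains to show that the equivalence relation on $\PP^1(A)$ generated by~\eqref{eq:rel} has a single
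class. This relation is $\GL_2(A)$-invariant. Taking $v=(x-1,c_j)$, we see that $(1,0)$ is equivalent to
$(x,c_j)$. So the stabilizer of the class of $(1,0)$ contains the upper triangular group and both matrices
$e_{21}(c_j/x)$. Conjugating by diagonal matrices, we find that it contains $e_{21}(c_1A+c_2A)=e_{21}(A)$.
Hence it is $\GL_2(A)$.
\end{proof}

Every component contains a positive vertex, so we obtain maps $[c,m]\colon\Pi\to\Pi$.

\begin{lem}\label{lem:W}
The maps $[c,m]$ are multiplicative in each argument. They generate an abelian group $W$ of permutations
that is transitive on $\Pi$.
\end{lem}
\begin{proof}
Let $\cE\in\cX_2$ be even with $\tau(\cE)\doteq c\ne0$. If its positive neighbours are $0$-neighbours, then
by~\eqref{eq:sym} the map $[c,m]$ sends the component of any class $\gamma$ to that of $\gamma m$.
Otherwise $[m,c]$ sends it to that of $\gamma m^{-1}$. Every positive vertex is adjacent to vertices $\cE$
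of both types. This gives multiplicativity and $[c,1]=[1,c]=\mathrm{id}$. Since $A_c$ is a group, the maps
are invertible. Transitivity follows from Lemma~\ref{lem:conn}, as a passage through a vertex with $\tau=0$
does not change the component.

If $cc'$ is coprime to $mm'$, expanding $[cc',mm']$ in two ways shows that $[c,m']$ commutes with $[c',m]$.
Given any two symbols $[c,m']$ and $[c',m]$, we can achieve this coprimality by changing $m'$ modulo $c^2$
and $m$ modulo $c'^2$.
\end{proof}

\begin{lem}\label{lem:thue}
Let $\pi\in k[x]$ be irreducible of degree $h\ge2$. Then $(A/\pi^2A)^\times$ is generated by the non-zero
polynomials of degree $<h$.
\end{lem}
\begin{proof}
We argue as in Thue's lemma. For a unit $\gamma$, the congruence $f\equiv\gamma g\pmod{\pi^2}$ with
$\deg f\le h$ and $\deg g<h$ is a system of $2h$ linear equations in $2h+1$ unknowns. A non-zero solution
has $g\ne0$, so $\gamma=f/g$. This lies in the subgroup in question unless $f$ is irreducible of degree
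$h$. There are fewer than $q^h/2$ monic irreducible polynomials of degree $h$. So the subgroup misses fewer
than $q^h(q^h-1)/2$ elements, which is half of the group. It is therefore the whole group.
\end{proof}

\begin{lem}\label{lem:bound}
The group $W$ is a quotient of $k/\FF_p$.
\end{lem}
\begin{proof}
Let $W_h$ be generated by the symbols in which at least one argument is an irreducible polynomial of degree
$\le h$. Then $W=\bigcup W_h$, and $W_h=W_{h-1}$ for $h\ge2$ by Lemma~\ref{lem:thue}. Thus $W=W_1$.

For $\alpha\in k^\times$, the map $m\mapsto\bigl(m(\alpha),\ell(m)(\alpha)\bigr)$ identifies
$\bigl(A/(x-\alpha)^2\bigr)^\times$ with $k^\times\times k$, and the image of $A^\times$ with
$k^\times\times\FF_p$. So $\sigma(x-\alpha,-)\colon A_{x-\alpha}\to k/\FF_p$ is an isomorphism. Hence there
are homomorphisms $\psi_\alpha,\psi'_\alpha\colon k/\FF_p\to W$ with
$$[x-\alpha,m]=\psi_\alpha\bigl(\sigma(x-\alpha,m)\bigr),\qquad
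[c,x-\alpha]=\psi'_\alpha\bigl(\sigma(c,x-\alpha)\bigr).$$
Their images generate $W$, so $W$ is an $\FF_p$-vector space. We show that all these homomorphisms
coincide.

For $\lambda\in k\setminus\FF_p$ set $r(\lambda)=(\lambda-1)/\lambda$. Then
$\sigma\bigl(x-\alpha,\,x-\alpha r(\lambda)\bigr)=\lambda$. Applying this to $\lambda+i$, we get
$$\psi_\alpha(\lambda)=\psi'_{\alpha r(\lambda+i)}(\lambda)\qquad\text{for all }i\in\FF_p .$$
So the function $\alpha\mapsto\psi'_\alpha(\lambda)$ is invariant under multiplication by each
$r(\lambda)/r(\lambda+i)$. The product of these elements is $r(\lambda)^p$. As $p$ is prime to $q-1$, the
function is invariant under $r(\lambda)$. Therefore
$\psi_\alpha=\psi'_\alpha$ and $\psi_{\alpha r(\lambda)}(\lambda)=\psi_\alpha(\lambda)$.

Let $f\colon W\to\FF_p$ be linear. We can write uniquely
$$f\bigl(\psi_\alpha(\lambda)\bigr)=\sum_{j=0}^{q-2}f_j(\lambda)\,\alpha^j ,$$
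where the maps $f_j\colon k\to k$ are additive and vanish on $\FF_p$. By the invariance just proved,
$f_j(\lambda)\ne0$ implies $r(\lambda)^j=1$. A non-zero additive map is non-zero at $q/2$ points or more,
and $r$ is injective. So if $f_j\ne0$, the $j$-th roots of unity make up more than half of $k^\times$, and
$j=0$. Hence $\psi_\alpha$ is independent of $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SL2} (ii)]
Since $\varphi$ is compatible with field extensions, we may assume that $k=\FF_q$. By
Lemmas~\ref{lem:pi0}, \ref{lem:W} and~\ref{lem:bound}, the index of $E_2(R)$ in $\SL_2(R)$ is at most
$q/p$. By (i), $E_2(R)$ is contained in $\ker\varphi$, which has index $q/p$. So the two groups are equal.
\end{proof}

\subsection{Application to elementary generation}

\begin{proof}[Proof of Corollary~\ref{cor:GE2}]
The ring $k[x^{\pm1}]$ is Euclidean, and the case $n\ge3$ is~\cite{BaMo} or Theorem~\ref{thm:main}~(iii).
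For $n=2$ apply Theorem~\ref{thm:SL2}, noting that $k/\ZZ=0$ exactly when $k$ is a finite prime field.

For $k=\FF_q$, the subgroup $E_2(R)$ has finite index in $\SL_2(R)$. It is generated by $\diag(x,x^{-1})$,
$\diag(y,y^{-1})$, and the finitely many elementary matrices whose off-diagonal entry is a constant
multiple of $1$, $x$, $y$ or $xy$.
\end{proof}

\end{document}
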